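# CM curves of genus two with good reduction outside a finite set of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite set $S$ of primes, only finitely many curves of genus 2 over $\overline{\mathbb Q}$ with simple CM Jacobian have potentially good reduction outside $S$. No condition is imposed on the CM field, on its real subfield, or on the endomorphism order. This answers two questions of Habegger and Pazuki for simple Jacobians.

## 1. Introduction

Call a curve $C/\overline{\mathbb Q}$ of genus 2 a *simple CM curve* if its Jacobian $A$ is simple and has complex multiplication. Then $\mathcal O=\operatorname{End}A$ is an order in a quartic CM field $K$ with no imaginary quadratic subfield. Let $F$ be the real quadratic subfield of $K$.

The surface $A$ has potentially good reduction everywhere, but $C$ can degenerate to a union of two elliptic curves. The primes where it does so govern the denominators of Igusa class polynomials. Upper bounds and intersection formulas for them are given in [GL, BY, LV]. In the opposite direction, the best result known to us is the following.

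**Theorem (Habegger–Pazuki [HP, Theorem 1.1]).** *Fix $F$. Only finitely many simple CM curves with $K\supset F$ cyclic over $\mathbb Q$ and $\mathcal O$ maximal have potentially good reduction everywhere.*

Explicit estimates are given in [FLL]. Habegger and Pazuki conjectured that their theorem extends to all orders containing $\mathcal O_F$. They also asked whether it holds when $F$ varies, and whether it holds when bad reduction is allowed at a fixed finite set of primes [HP, §1]. We remove all these restrictions at once.

**Theorem 1.** *Let $S$ be a finite set of primes. Up to isomorphism, only finitely many simple CM curves have potentially good reduction at all places not above $S$.*

For a quantitative form, put $H=|\operatorname{disc}\mathcal O|$ and let $h$ be the stable Faltings height of $A$. Let $\chi_{10}$ be Igusa's cusp form, scaled to have coprime integer Fourier coefficients. Let $\beta_p(C)$ be the mean of $-\log|\chi_{10}(A^\sigma)|_p$ over the embeddings $\sigma$ of a field of definition into $\overline{\mathbb Q}_p$, the norm being given by the abelian scheme extending $A^\sigma$. Then $\beta_p(C)\ge0$, with equality exactly when $C$ has potentially good reduction above $p$ (see §6).

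**Theorem 2.** *As $H\to\infty$ among all simple CM curves:*

1. *$h\ge c\log H$ for an absolute constant $c>0$;*
2. *$\sum_p\beta_p(C)=(10+o(1))\,h$;*
3. *$\beta_p(C)=o(\log H)$ for each fixed prime $p$.*

We do not treat non-simple Jacobians, and we do not claim effectivity.

**Method.** Herrero, Menares and Rivera-Letelier [HMR1] locate CM points and Hecke orbits $p$-adically without any spectral equidistribution theorem. Local rigidity at $p$ limits how closely they can approach a given point (their Corollary B and Theorem 4.1). What remains is a count of homomorphisms between reductions, which is a count of ideals of given norm (their Lemma 5.5). In [HMR2] they apply $p$-adic non-concentration to singular moduli that are $S$-units.

In §4 we prove an analogous non-concentration statement for the divisor of products in the Siegel threefold, also by local rigidity and a count. The isolation of torsion points used there resembles the isolation of ordinary CM points. The same count works at the archimedean place, in the spirit of Linnik's basic lemma and of [BHK]. It replaces the equidistribution on a Hilbert modular surface that forced [HP] to fix $F$. The height is bounded below in §3 and the cusp is treated in §5. As in [HP], we conclude by writing $h$ as a sum of local terms.

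## 2. Galois orbits

Throughout, $H$ is large. Implied constants are absolute, except for dependence on $\varepsilon$ and, in §4, on $p$. The value of $\varepsilon$ may change from line to line.

Let $\Sigma$ be the set of primes dividing $2H$, or $2pH$ when a prime $p$ has been fixed. A *$\Sigma$-number* is a positive integer $g$ composed of these primes, and $g_\ell$ is its $\ell$-part. We use freely that
$$O(1)^{\#\Sigma}\ll H^\varepsilon,\qquad \sum_{g\ \Sigma\text{-number}}g^{-\varepsilon}\ll H^\varepsilon,\qquad \sum_{\ell\in\Sigma}\frac{\log\ell}{\ell}+\prod_{\ell\in\Sigma}\Big(1+\frac1\ell\Big)\ll\log\log H .$$
Let $\chi$ be the quadratic character of $K/F$. By the Brauer–Siegel theorem, $L(1,\chi)\gg H^{-\varepsilon}$.

### 2.1. Lattices

Let $\Lambda=H_1(A(\mathbb C),\mathbb Z)$, with its unimodular alternating form $\psi$ and the Hermitian norm $\|\cdot\|$ of the polarization. Put $K^-=\{c\in K:\bar c=-c\}$ and $\mathcal O^-=\mathcal O\cap K^-$. Fix a basis $a,b$ of $\mathcal O^-$ and let $D$ be its Gram determinant for the trace form.

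Let $e$ generate the trace-zero part of $\mathcal O\cap F$, and put $\Delta=e^2$, a nonsquare integer. Since $\mathbb Z\oplus\mathbb Ze\oplus\mathcal O^-\supset4\mathcal O$, we have $H=\Delta D$ up to a bounded power of 2.

Write $|c|$ for the largest absolute value of a conjugate of $c$. A nonzero $c\in\mathcal O^-$ generates $K$, so $H\le|\operatorname{disc}\mathbb Z[c]|\ll|c|^{12}$. Hence
$$|c|\gg H^{1/12}\quad(0\ne c\in\mathcal O^-),\qquad H^{1/3}\ll D\ll H. \tag{2.1}$$

Define $\mu:\Lambda_{\mathbb Q}\to K^-$ by $\operatorname{tr}(c\,\mu(\lambda))=\psi(c\lambda,\lambda)$ for $c\in K^-$. Then $\mu(z\lambda)=z\bar z\mu(\lambda)$ for $z\in K$, and $|\mu(\lambda)|\asymp\|\lambda\|^2$. Moreover $\mu(\Lambda)$ lies in the trace dual $\mathfrak n\subset K^-$ of $\mathcal O^-$, a lattice of covolume $\asymp D^{-1/2}$.

Let $V$ be the five-dimensional space of $\psi$-self-adjoint endomorphisms of $\Lambda_{\mathbb Q}$ of trace zero. For $x\in V$ the square $x^2=Q(x)$ is a scalar. Put $(x,x')=\frac12(xx'+x'x)$. The lattice $L=V\cap\operatorname{End}\Lambda$ has a fixed isometry class, is unimodular at odd primes, and satisfies $Q(L)\subset\mathbb Z$. The vector $e$ is primitive in $L$. Put $W=e^\perp$.

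### 2.2. Tori

Consider the $\mathbb Q$-tori
$$G=\{t\in K^\times:t\bar t\in\mathbb G_m\},\qquad K^1=\{t:t\bar t=1\},\qquad T=G/\mathbb G_m .$$
Both $K^1$ and $T$ have Lie algebra $K^-$. The torus $T$ acts on $V$ by conjugation.

Let $\pm\epsilon_1,\pm\epsilon_2$ be the weights of $K^1$ on $\Lambda_{\mathbb Q}$, where $\epsilon_1,\epsilon_2$ form the CM type of $A$. The weights on $W$ are $\pm\epsilon_1\pm\epsilon_2$. They correspond to the four CM types of $K$, which the Galois group permutes transitively. The weight $\epsilon_1+\epsilon_2$ has as field of definition the reflex field $E$, whose real subfield is $E^+=\mathbb Q(\sqrt{D/\Delta})$.

The weights $\epsilon_1\pm\epsilon_2$ form a basis of the character group of $T$. So $T$ is the norm-one torus of $E/E^+$, and $W$ is a Hermitian line over $E$. Let $\nu:W\to E^+$ be its Hermitian form, so that $Q=\operatorname{tr}\nu$ on $W$. The reflex norm followed by $G\to T$ is $z\mapsto z/\bar z$. By Hilbert's Theorem 90 this map is surjective on adelic points.

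For $t\in G(\mathbb A_f)$ let $A_t$ be the principally polarized surface with lattice $\Lambda_t=\Lambda_{\mathbb Q}\cap t\widehat\Lambda$. Write $\mathbb E$ and $\mathbb P$ for mean and probability over $t\in G(\mathbb Q)\backslash G(\mathbb A_f)$.

By the main theorem of complex multiplication and the surjectivity just noted, $A_t$ is uniformly distributed over the conjugates of $A$ over $E$. The mean over all conjugates is the average of four such means, taken for surfaces with the same $H$ and $h$. It therefore suffices to bound $\mathbb E$.

### 2.3. A mass formula

Write $c\cdot x$ for the action of the Lie algebra $K^-$. It is $cx$ on $\Lambda_{\mathbb Q}$ and $cx-xc$ on $V$. If $x$ lies in a $\mathbb Z_\ell$-lattice stable under $a$ and $b$, its *content* is the largest power of $\ell$ dividing $(a\cdot x)\wedge(b\cdot x)$.

Let $T_0$ be $K^1$ acting on $\Lambda_{\mathbb Q}$, or $T$ acting on $V$ or on its twist $V'$ of §4. Let $M_\ell$ be $\Lambda_\ell$, respectively $L_\ell$. For $\ell\in\Sigma$ we allow any lattice stable under $a,b$. For a $\Sigma$-number $g$, let $\Omega_g=\prod_\ell\Omega_{g,\ell}$ be the set of vectors of $\prod M_\ell$ having content $g_\ell$ at each $\ell\in\Sigma$.

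**Lemma 3.** *Let $x$ be a rational vector whose Hermitian norm, $\mu(x)$ or $\nu(x_W)$, is nonzero. The mean of $\#(T_0(\mathbb Q)x\cap t\Omega_g)$ over $T_0(\mathbb Q)\backslash T_0(\mathbb A_f)$ is*
$$\ll\frac{(\log\log H)^2}{\sqrt D\,L(1,\chi)}\;r(x)\prod_{\ell\in\Sigma}w_\ell ,\qquad w_\ell=\operatorname{vol}\{t\in T_0(\mathbb Q_\ell):t^{-1}x\in\Omega_{g,\ell}\}.$$
*Here volumes come from the invariant form dual to $a\wedge b$. The number $r(x)$ counts the integral ideals $\mathfrak A$ of $K$, respectively $E$, for which $\mathfrak A\bar{\mathfrak A}$ is the prime-to-$\Sigma$ part of the Hermitian norm. Moreover $w_\ell\le40g_\ell$.*

*Proof.* The tori $K^1$ and $T$ are isogenous, so both have Artin $L$-function $L(s,\chi)$. Both have Tamagawa number 2 [O], and their real points have volume $\asymp D^{-1/2}$. The stabilizer of $x$ is trivial. Unfolding shows that the mean is
$$\asymp D^{-1/2}L(1,\chi)^{-1}\prod_\ell L_\ell(1,\chi)w_\ell .$$
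For $\ell\notin\Sigma$ the lattice $\Lambda_\ell$, respectively $L_\ell\cap W_\ell$, is a unimodular Hermitian line over the maximal order. The group $T_0(\mathbb Z_\ell)$ has volume $L_\ell(1,\chi)^{-1}$, and its orbits on vectors of a given norm inject into the set of ideals of that norm. This gives the first bound.

For the second, use coordinates for $M_\ell$. At a point of content $g_\ell$, one of the at most ten projections of the orbit to a coordinate plane $\mathbb Z_\ell^2$ has Jacobian of absolute value $1/g_\ell$. The orbit is cut out by two quadratic equations and at most one linear equation. By Bézout's theorem, a fibre of the projection contains at most four such points. The change of variables formula gives $w_\ell\le40g_\ell$. ∎

## 3. The height

For maximal orders the following argument goes back to Colmez [C2]. Mocz [Mo] studied the variation of $h$ in a CM isogeny class. We need a bound that is uniform in both the field and the order.

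**Proposition 4.** *We have $h\gg\log H$ and*
$$L(1+1/\log H,\chi)\ll L(1,\chi)\,h/\log H. \tag{3.1}$$

*Proof.* Let $A'$ be the surface with lattice $\mathcal O_K\Lambda$. Its height depends only on its CM type [C1], and the four types are conjugate. Let $\mathcal L(s)$ be the completed $L$-function of $\chi$, with conductor $d_K/d_F\ge\sqrt{d_K}$ and zeros $\varrho$. The averaged Colmez formula [AGHM, YZ] gives
$$2h(A')+O(1)=\frac{\mathcal L'}{\mathcal L}(1)=\sum_\varrho\operatorname{Re}\frac1{1-\varrho}. \tag{3.2}$$
Pairing $\varrho$ with $1-\bar\varrho$ shows that the sum is at least $\frac12\sum_\varrho(1+(\operatorname{Im}\varrho)^2)^{-1}\ge\frac14(\mathcal L'/\mathcal L)(2)$. Thus $h(A')\ge c\log d_K-O(1)$.

We now compare $h$ with $h(A')$. For a lattice $M\subset K_\ell$ put $\widetilde M=M\otimes\mathcal O_{\mathbb C_\ell}$. For a CM type $\Phi$, let $M_\Phi$ be the intersection of $\widetilde M$ with the sum of the eigenlines in $\Phi$. Put
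$$d_\Phi(M)=\log[\widetilde M:M_\Phi\oplus M_{\bar\Phi}]\ge0,$$
where an index means $|\det|_\ell^{-1}$.

Fargues proved that the cohomology of the integral Hodge–Tate complex of an $\ell$-divisible group over $\mathcal O_{\mathbb C_\ell}$ is killed by $\ell^{2/(\ell-1)}$ ([Fa, Théorème II.1.1]; see also [SW, §4.3]). So, at a place where $A$ has type $\Phi$, its Lie algebra embeds functorially in $(\Lambda_\ell)_\Phi$ with index $\ell^{O(1/\ell)}$. The same holds for $A'$. Each type occurs for a quarter of the embeddings into $\mathbb C_\ell$. Faltings' isogeny formula therefore gives
$$h=h(A')+\frac18\sum_{\ell\in\Sigma}\sum_\Phi\big(d_\Phi(\Lambda_\ell)-d_\Phi(\mathcal O_{K,\ell})\big)+O(\log\log H). \tag{3.3}$$
Clearly $d_\Phi(\mathcal O_{K,\ell})\ll\log|d_K|_\ell^{-1}$. We bound the double sum below in two ways.

First, $d_\Phi$ is invariant under $K_\ell^\times$, takes values in a discrete set, and satisfies
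$$d_\Phi(M+M')+d_\Phi(M\cap M')\le d_\Phi(M)+d_\Phi(M').$$
This local analogue of Rémond's parallelogram inequality holds because $(M\cap M')_\Phi=M_\Phi\cap M'_\Phi$ and $(M+M')_\Phi\supset M_\Phi+M'_\Phi$. Hence sums of minimizing lattices are minimizing. For odd $\ell$ the units of $\mathcal O_{K,\ell}$ span it, so $\mathcal O_{K,\ell}$ is a minimizer. Since $|d_K|_2\gg1$, the double sum is at least $-O(1)$.

Second, let $d=\max_\Phi d_\Phi(\Lambda_\ell)$. The projector attached to a type has norm at most $\exp(d)$ on $\widetilde\Lambda_\ell$. The projector onto an eigenline is a product of two of these. So $\mathcal O_K$ acts with norm at most $\exp(2d)$, and $[\mathcal O_{K,\ell}:\mathcal O_\ell]\le\exp(8d)$. The double sum is thus at least $\frac18\log[\mathcal O_K:\mathcal O]-O(\log d_K)$.

Since $H=[\mathcal O_K:\mathcal O]^2d_K$, a suitable convex combination of the two bounds gives $h\gg\log H$. The first bound also gives $h(A')\ll h$.

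Finally put $s_0=1+1/\log H$. By the classical zero-free region [IK, Theorem 5.35], all zeros satisfy $|1-\varrho|\gg1/\log H$, except possibly one real zero $\varrho_0$. For $1\le s\le s_0$, the other zeros contribute $O((\mathcal L'/\mathcal L)(s_0))=O(\log H)$ to $(\mathcal L'/\mathcal L)(s)$. By (3.2), $1/(1-\varrho_0)\ll h$. Integrating over $[1,s_0]$ gives $L(s_0,\chi)/L(1,\chi)\ll1+h/\log H$, which proves (3.1). ∎

## 4. CM points avoid the locus of products

Fix a place $v$ of $\mathbb Q$ and $0<\delta\le1$. We say that $A_t$ is *$\delta$-close to a product* in the following cases.

- For $v=\infty$: it has a Siegel-reduced period matrix $Z=(z_{ij})$ with $|z_{12}|^2\le\delta$.
- For $v=p$ and $\delta=p^{-n}$, with an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$ fixed: its reduction over $\overline{\mathbb Z}_p/p^{n+2}$ is a product of elliptic curves with the product polarization.

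**Proposition 5.** *$\mathbb P(A_t\text{ is }\delta\text{-close to a product})\ll H^\varepsilon\sqrt\delta$.*

### 4.1. An involution and its invariants

Let $v=\infty$. In the symplectic basis giving $Z$, the involution $x=\operatorname{diag}(1,-1,1,-1)$ lies in $V\cap t\widehat L$. The real plane with weights $\pm(\epsilon_1+\epsilon_2)$ consists of the elements that anticommute with the complex structure. The form $Q$ is negative on this plane and positive on its complement. A direct computation shows that the component of $x$ in this plane has square $-|z_{12}|^2/\det\operatorname{Im}Z$, which is $O(\delta)$.

Let $v=p$, and suppose that some $A_t$ reduces to a product. Since $K$ embeds in $\operatorname{End}^0\bar A$ and has no imaginary quadratic subfield, the special fibre $\bar A$ is supersingular. Let $V'$ be the space of Rosati-symmetric elements of trace zero in $\operatorname{End}^0\bar A$. It is a positive definite form of $V$, containing $e$, and $T$ acts on it with the same weights. For $\ell\ne p$ we have $V'_\ell=V_\ell$.

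Let $M_p\subset V'_p$ be the lattice of elements that act integrally on the $p$-divisible group of $A$ modulo $p^{n+2}$. The element $t_p$ induces an isomorphism $A[p^\infty]\to A_t[p^\infty]$. So, if $A_t$ is $\delta$-close to a product, the involution $x=(1,-1)$ of the product satisfies $t^{-1}x\in M_p\times\prod_{\ell\neq p}L_\ell$. We keep the notation $W$, $\nu$ for $V'$.

In both cases $Q(x)=1$. Let $\theta=\sqrt{D/\Delta}\in E^+$ act on $W$, and set $\theta e=0$. Following the parametrization in [BY], attach to $x$ the invariants
$$k=(x,e)\in\tfrac12\mathbb Z,\qquad \nu=\nu(x_W)\in E^+,\qquad q=(\theta x,x)=\operatorname{tr}(\theta\nu)\in\mathbb Q .$$
As $\Delta$ is not a square, $x_W\ne0$ and hence $\nu\ne0$. The pair $(k,\nu)$, or equivalently $(k,q)$, determines the $T(\mathbb Q)$-orbit of $x$.

Let $\nu_1,\nu_2$ be the real conjugates of $\nu$. If $c\in K^-$ has eigenvalues $ic_1,ic_2$ on the CM type, then $Q(c\cdot x)=\nu_1(c_1+c_2)^2+\nu_2(c_1-c_2)^2$. So the Gram determinant $P$ of $a\cdot x,\ b\cdot x$ satisfies
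$$\operatorname{tr}\nu=1-\frac{k^2}\Delta,\qquad P=D\nu_1\nu_2=\frac\Delta4(q_k^2-q^2),\quad\text{where } q_k=\theta\Big(1-\frac{k^2}\Delta\Big). \tag{4.1}$$
For a place $u$ put $\delta_u=\delta$ if $u=v$, and $\delta_u=1$ otherwise. In both cases
$$|k|\ll\sqrt\Delta,\qquad|\nu_1|\ll\delta_\infty,\qquad|\nu_2|\ll1. \tag{4.2}$$

### 4.2. Rigidity at $p$

Let $v=p$. Our embedding determines a prime $\mathfrak P$ of $E$ and a prime $\mathfrak p$ of $E^+$. Let $\pi$ be the orthogonal projection of $V'_p$ onto $W_{\mathfrak p}$.

**Lemma 6.** *For $y\in M_p$ and $y'\in M_p\cap W_{\mathfrak p}$ we have $|Q(\pi y)|_p\ll1$ and $|(y',y)|_p\ll\delta$.*

*Proof.* For $m\ge2$ the logarithm identifies the kernel of $A(\overline{\mathbb Z}_p)\to A(\overline{\mathbb Z}_p/p^m)$ with $p^m\operatorname{Lie}A$. It follows that each $p^n$-torsion point modulo $p^{n+2}$ is congruent modulo $p^2$ to a unique point of $A[p^n](\overline{\mathbb Z}_p)$.

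Let $y$ be an endomorphism of $A[p^\infty]$ modulo $p^{n+2}$. For $\zeta\in A[p^n](\overline{\mathbb Z}_p)$, define $\rho(y)\zeta$ to be the torsion point congruent to $y(\zeta)$ modulo $p^2$. Then $\rho$ is a ring homomorphism to $\operatorname{End}(\Lambda/p^n\Lambda)$.

Let $z\in\mathcal O_{E,\mathfrak P}^\times$, let $t\in G(\mathbb Q_p)$ be its reflex norm, and let $\tau=z/\bar z$ be the image of $t$ in $T(\mathbb Q_p)$. The main theorem of complex multiplication gives an element $\sigma$ of the inertia group and a $K$-linear quasi-isogeny $f:A\to A^\sigma$ such that $\sigma=ft$ on adelic Tate modules. So $ft$ is an isomorphism $A[p^\infty]\to A^\sigma[p^\infty]$.

Since $\sigma$ is trivial on the residue field, $f$ reduces to the identity, as one sees on prime-to-$p$ torsion. For $y\in M_p$, the endomorphism $(ft)^{-1}y^\sigma(ft)$ is therefore $t^{-1}yt$. Because $ft$ and $\sigma$ agree on $p$-power torsion points, it has the same image under $\rho$ as $y$. We conclude that
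$$\tau M_p=M_p,\qquad\rho((1-\tau)M_p)=0 .$$

The element $\tau$ is trivial on the orthogonal complement of $W_{\mathfrak p}$. There are only finitely many possibilities for the algebra with involution $E\otimes\mathbb Q_p$. So we can choose $z$ such that $\det(1-\tau\mid W_{\mathfrak p})$ has valuation $j=O_p(1)$. By Cayley–Hamilton, $p^j\pi\in(1-\tau)\mathbb Z_p[\tau]$.

Thus $p^j\pi M_p\subset M_p\cap\ker\rho$, which gives the first assertion. Applying $\rho$ to $2p^j(y',y)=(p^jy')y+y(p^jy')$ gives the second. ∎

### 4.3. Local constraints

Fix a $\Sigma$-number $g$. We consider only those involutions $x$ for which $t^{-1}x\in\Omega_g$. Put $s(k)=\gcd(4k^2,\Delta)^{1/2}$, and let $s_\ell$ be its $\ell$-part.

**Lemma 7.** *For $\ell\in\Sigma$ we have $|P|_\ell\ll\delta_\ell g_\ell^{-2}$, with implied constant 1 if $\ell\ne2,v$. For fixed $k$, the possible values of $q$ lie in two sets of $\ell$-adic diameter $\ll\sqrt{\delta_\ell}\,s_\ell/g_\ell$.*

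*Proof.* Replace $x$ by $t_\ell^{-1}x\in M_\ell$, and write $|\cdot|$ for $|\cdot|_\ell$. The number $P/g_\ell^2$ is the Gram determinant of the saturation of $\langle a\cdot x,b\cdot x\rangle$. This proves the first assertion for $\ell\ne v$. For $\ell=v=p$ this saturation has a basis whose first vector lies in $W_{\mathfrak p}$, and Lemma 6 supplies the factor $\delta$.

If $|k^2/\Delta|$ is below a fixed constant, then $s_\ell\asymp|\Delta|^{-1/2}$. By (4.1) we have $\min_\pm|q\pm q_k|\ll|P/\Delta|^{1/2}$, as required. So suppose that $|k^2/\Delta|$ exceeds a large constant. Then $s_\ell\asymp|k|^{-1}$.

Let $\ell=v=p$. Now $|\operatorname{tr}\nu|$ is large, while $|Q(\pi x)|\ll1$. So $p$ splits in $E^+$, and $\nu=(\nu',\nu'')$ with $|\nu'|\ll1$ and $|\nu''|=|k^2/\Delta|$. One of $q\pm q_k$ has absolute value $|2\theta\nu'|$, and
$$|\theta\nu'|^2\ll|\theta^2\nu'|=|P|/|k|^2 .$$
This is the required bound.

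Let $\ell\ne v$. Since $Q(x)=1$, $\ell\mid Q(e)$ and $e$ is primitive, the vectors $x,e$ span a saturated sublattice of $L_\ell$. The vectors $e,x,\theta x$ span the orthogonal complement of $\langle a\cdot x,b\cdot x\rangle$ and have Gram determinant $4P$. By duality, $e\wedge x\wedge\theta x$ is divisible by $g_\ell$, up to a bounded power of 2. Hence
$$\theta x=\alpha x+\gamma e+O(1/g_\ell)$$
for some $\alpha,\gamma\in\mathbb Q_\ell$, with the error measured $\ell$-adically. In particular $q=\alpha+\gamma k+O(1/g_\ell)$.

Take a second such vector $x'$ with the same $k$. The identities $(\theta x,e)=(\theta x',e)=0$ and $(\theta x,x')=(x,\theta x')$ give
$$(\alpha-\alpha')k+(\gamma-\gamma')\Delta=O(1/g_\ell),\qquad(\alpha-\alpha')(x,x')+(\gamma-\gamma')k=O(1/g_\ell).$$
This system has determinant of absolute value $|k|^2$. So $|\alpha-\alpha'|\ll1/(g_\ell|k|)$ and $|\gamma-\gamma'|\ll1/(g_\ell|k|^2)$. It follows that $|q-q'|\ll1/(g_\ell|k|)$. ∎

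### 4.4. Proof of Proposition 5

We claim that, for fixed $g$, the number of possible pairs $(k,\nu)$ is
$$\ll H^\varepsilon\sqrt{\delta D}/g. \tag{4.3}$$

We first count the values of $k$. Let $\mathfrak g$ be the part above $\Sigma$ of the fractional ideal $(\nu)$. By (4.1) and (4.2), $4\Delta D\nu$ is an algebraic integer of norm $H^{O(1)}$. So there are $\ll H^\varepsilon$ possibilities for $\mathfrak g$, and we fix one.

Lemma 7 gives $\delta_\infty/N\mathfrak g\ll\delta D/g^2$. Also $\delta_\infty/N\mathfrak g\gg1$, since $0\ne\nu\in\mathfrak g$. A box with sides parallel to the axes and area less than $N\mathfrak g$ contains at most one point of $\mathfrak g$. By (4.2), the differences $\nu-\nu'$ therefore take $\ll\delta D/g^2$ values.

Each difference determines $k^2-k'^2=-\Delta\operatorname{tr}(\nu-\nu')$. If this number is nonzero, it determines $(k,k')$ up to $O(H^\varepsilon)$ choices by the divisor bound. So the number $m$ of values of $k$ satisfies $m^2\ll m+H^\varepsilon\delta D/g^2$, and $m$ obeys the bound (4.3).

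Now fix $k$. By (4.2), $q$ lies in a real interval of length $\ll\delta_\infty\sqrt{D/\Delta}$. It is integral outside $\Sigma$. By Lemma 7 and the product formula, the number of values of $q$ is
$$\ll H^\varepsilon\big(1+\sqrt{\delta D/\Delta}\;s(k)/g\big).$$
Finally $\sum_{|k|\ll\sqrt\Delta}s(k)\ll H^\varepsilon\sqrt\Delta$, because $s(0)=\sqrt\Delta$ and $s(k)\le\gcd(2k,\Delta)$. This proves (4.3).

By Lemma 3, each pair $(k,\nu)$ contributes $\ll H^\varepsilon g/\sqrt D$ to the probability. Since $g^2\ll D$, there are $\ll H^\varepsilon$ values of $g$. The proposition follows. ∎

## 5. CM points avoid the cusp

Let $Y(A_t)$ be the inverse square of the length of a shortest nonzero period of $A_t$, measured with its principal polarization.

**Proposition 8.** *$\mathbb E\,Y(A_t)\ll h\,(\log\log H)^{O(1)}/\log H$.*

Here a loss of $H^\varepsilon$ would be fatal, so we need a sharper count. For nonzero $\lambda\in\Lambda_t$, let $g(\lambda)$ be the product of its contents at the primes of $\Sigma$. Put $\eta=\kappa/2$, where $\kappa<1/12$ is the absolute constant of Lemma 10 below.

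### 5.1. Periods of large content

**Lemma 9.** *Let $g>1$ be a power of $\ell$. The vectors $\lambda\in\Lambda_\ell$ with $g\mid a\lambda\wedge b\lambda$ lie in the union of two sublattices of finite index at least $g^{1/8}$.*

*Proof.* Norms in this proof are $\ell$-adic. For each such $\lambda$, the elementary divisor theorem gives a primitive $c\in\mathcal O_\ell^-$ with $\|c\lambda\|\le g^{-1/2}$. Primitive elements of $\mathcal O_\ell^-$ are primitive in $\operatorname{End}\Lambda_\ell$. So we are done if all these $\lambda$ satisfy $\|a\lambda\|\le g^{-1/8}$.

Otherwise fix such a pair $(\lambda_0,c_0)$ with $\|a\lambda_0\|>g^{-1/8}$, and consider any other pair $(\lambda,c)$. If $\|c\wedge c_0\|\le g^{-1/4}$, then $\|c_0\lambda\|\le g^{-1/4}$. This defines the first sublattice.

If not, consider the linear form $c'\mapsto\psi(c'\lambda_0,\lambda)=\psi(c'\lambda,\lambda_0)$ on $\mathcal O_\ell^-$. It has absolute value at most $g^{-1/2}$ at both $c$ and $c_0$. Hence $|\psi(a\lambda_0,\lambda)|\le g^{-1/4}$. This defines the second sublattice. ∎

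We use the period theorem of Gaudron and Rémond [GR, Théorème 1.2] in the following form. For a geometrically simple abelian surface $B$ with a polarization of degree $2N$, the mean over all complex embeddings of the inverse square of the shortest period is
$$\ll N^{-1/2}\max(1,h(B),\log N).$$

By Lemma 9, $\Omega_g$ is covered by at most $2^{\#\Sigma}$ sublattices $\widehat\Lambda'\subset\widehat\Lambda$, each of index $N\ge g^{1/8}$. The lattices $t\widehat\Lambda'$ describe the conjugates over $E$ of a simple surface $B$ with $h(B)\le h+O(\log N)$. Give $B$ the pulled-back polarization, which has degree $2N$.

It follows that shortest periods with $g(\lambda)=g$ contribute $\ll2^{\#\Sigma}hg^{-1/24}$ to $\mathbb E\,Y$. Summing over $g$, those with $g(\lambda)>H^\eta$ contribute
$$\ll hH^{-\eta/30}. \tag{5.1}$$

### 5.2. Periods of small content

A $G$-orbit is a union of $K^1$-orbits of surfaces with the same endomorphism ring. So for the remaining periods it suffices to average over $K^1$.

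For $U\ge1$, let $\mathcal N(U)$ be the mean number of $\lambda\in\Lambda_t$ with $g(\lambda)\le H^\eta$ and $1\le U|\mu(\lambda)|\le2$. These periods contribute
$$\ll1+\sum_{U=1,2,4,\dots}U\mathcal N(U) \tag{5.2}$$
to $\mathbb E\,Y$.

By (2.1), nonzero vectors of $\mathfrak n$ have size $\gg H^{1/12}/\sqrt D$. So $\mathcal N(U)=0$ for $U>\sqrt D$. Lemma 3 and a count of the points of $\mathfrak n$ give
$$\mathcal N(U)\ll H^{\eta+\varepsilon}\big(U^{-2}+U^{-1}H^{-1/12}\big).$$
Hence the terms of (5.2) with $U>H^\kappa$ sum to $o(1)$. From now on $U\le H^\kappa$.

Contracting the symplectic volume form with $a\lambda$ and $b\lambda$ gives $\pm\frac14\,d\psi(a\lambda,\lambda)\wedge d\psi(b\lambda,\lambda)$. So, up to a fixed factor at 2, the weight $w_\ell$ of Lemma 3 is the density at $y=\mu(\lambda)$ of the image under $\mu$ of Haar measure on $\Omega_{g,\ell}$.

Write $g_\ell=\ell^j$, increasing $j$ by 2 if $\ell=2$. By Hensel's lemma, $\mu$ maps each coset of $\ell^{j+1}\Lambda_\ell$ in $\Omega_{g,\ell}$ uniformly onto a coset of a lattice containing $\ell^{2j+1}\mathfrak n_\ell$. So the density is periodic modulo $\ell^{2j+1}$. For $\ell\nmid2g$ it is at most
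$$\omega_\ell(y)=\ell^{-2}\,\#\{\lambda\in\Lambda/\ell\Lambda:\mu(\lambda)\equiv y\bmod\ell\mathfrak n\},$$
a function of mean 1.

Let $w_g(y)$ be the product of the densities for $\ell\mid2g$ and of the functions $\omega_\ell$ for the other $\ell\in\Sigma$. The first product has period at most $32g^3$. Let $m_g$ be the mean of $w_g$. By Lemma 9, the vectors of content greater than 1 have measure at most $2/\ell$ in $\Lambda_\ell$. Hence
$$\sum_gm_g\le\prod_{\ell\in\Sigma}(1+2/\ell)\ll(\log\log H)^2. \tag{5.3}$$

For $0\ne y\in\mathfrak n$, the prime-to-$\Sigma$ part of $y\mathcal O_K$ comes from an ideal $\mathfrak a_y$ of $\mathcal O_F$. Let $r(\mathfrak a)$ be the number of ideals of $\mathcal O_K$ of relative norm $\mathfrak a$. Fix a smooth function $\varphi\ge0$ on $K^-\otimes\mathbb R=\mathbb R^2$, compactly supported away from 0, with $\varphi(y)\ge1$ for $1\le|y|\le2$. Lemma 3 gives
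$$\mathcal N(U)\ll\frac{(\log\log H)^2}{\sqrt D\,L(1,\chi)}\sum_{g\le H^\eta}\ \sum_{y\in\mathfrak n}\varphi(Uy)\,w_g(y)\,r(\mathfrak a_y). \tag{5.4}$$

### 5.3. Level of distribution

Put $X=m_gU^{-2}\operatorname{covol}(\mathfrak n)^{-1}\int\varphi$, so that $X\asymp m_g\sqrt D/U^2$.

**Lemma 10.** *There is an absolute $\kappa>0$ such that, for $\mathfrak d$ prime to $\Sigma$ and $g,U,N\mathfrak d\le H^\kappa$,*
$$\sum_{y\in\mathfrak n,\ \mathfrak d\mid\mathfrak a_y}\varphi(Uy)w_g(y)=X\Big(\frac1{N\mathfrak d}+O(H^{-3\kappa})\Big).$$

*Proof.* Let $\ell\in\Sigma$ with $\ell\nmid2g$. The quadratic forms $\psi(c\lambda,\lambda)$, for $c\in\mathcal O^-/\ell$, form a two-dimensional space. Let $r_\ell\ge2$ be their generic rank. The rank drops on at most four lines.

If some $c$ has rank one, then $r_\ell\le3$. Indeed, $c$ is then a multiple of $\lambda\mapsto\psi(\lambda,\lambda_0)\lambda_0$. A skew-adjoint $c'$ commuting with $c$ satisfies $\lambda_0\cdot c'\lambda_0=0$ in the symmetric square, so it kills $\lambda_0$.

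Put $R=\prod\ell^{4-r_\ell}$, over these primes. Let $\kappa_0>0$ be a small constant.

**Case 1: $R\le DH^{-\kappa_0}$.** We apply Poisson summation. The zero frequency gives the main term.

The Fourier coefficient of $\omega_\ell$ at $c/\ell$ is a Gauss sum of absolute value $\ell^{-\operatorname{rank}(c)/2}$. It is bounded by a weighted sum of the indicator functions of at most six lattices:

- $\mathcal O^-$, with weight 1;
- $\ell^{-1}\mathcal O^-$, with weight $\ell^{-r_\ell/2}$;
- the lattice attached to each line of rank $r<r_\ell$, with weight $\ell^{-r/2}$.

Multiplying over $\ell$, we obtain at most $6^{\#\Sigma}$ lattices $B\supset\mathcal O^-$. If $B$ has index $I$ and weight $u$, the remarks on ranks show that $uI\le\sqrt R$ and $I\le u^{-2}$.

A nonzero $c\in B$ satisfies $|c|^4\ge\det c\ge u^2$, by the rank conditions. It also satisfies $|c|\gg u^2H^{1/12}$, by (2.1). Together these give $|c|\gg uH^{1/36}$.

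The remaining factors of the summand, including the condition $\mathfrak d\mid\mathfrak a_y$, have period $M=H^{O(\kappa)}$ and Fourier coefficients at most $m_g$. For $U'\ge1$,
$$u\cdot\#\{0\ne c\in M^{-1}B:|c|\le U'\}\ll(MU')^2\big(\sqrt{R/D}+H^{-1/36}\big).$$
Since $\widehat\varphi$ decays rapidly, the nonzero frequencies contribute
$$\ll XH^{O(\kappa)+\varepsilon}\big(H^{-\kappa_0/2}+H^{-1/36}\big). \tag{5.5}$$

**Case 2: $R>DH^{-\kappa_0}$.** On $\mathcal O^-$ write $\det c=D'\,n(c)^2$, where $n$ is the primitive integral binary form proportional to the norm form of the $F$-line $K^-$. Its discriminant $\Delta'$ is the discriminant of the multiplier ring of $\mathcal O^-$ in $F$, and $D=4D'\Delta'$. Since $n$ represents units at every prime, $R\mid D'$. Hence $\Delta'D'/R\le H^{\kappa_0}$, and in particular $d_F\le H^{\kappa_0}$.

Let $\Sigma_1$ be the set of $\ell\in\Sigma$ not dividing $2g\Delta'D'/R$. We claim that $\Lambda_\ell$ is stable under $\mathcal O_F$ for $\ell\in\Sigma_1$.

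Choose $c\in\mathcal O_\ell^-$ with $n(c)$ a unit. Then $\mathcal O_\ell^-=c\,\mathcal O_{F,\ell}$. The valuation of $\det c$ is $4-r_\ell$, and the corank of $c$ modulo $\ell$ is at least $4-r_\ell$. So the two are equal, and $\ell\Lambda_\ell\subset c\Lambda_\ell$.

Suppose that $\mathcal O_\ell\cap F_\ell$ is not maximal. Then it contains an element $f\in\ell\mathcal O_{F,\ell}$ that is nonzero on $\Lambda/\ell$. The form $\psi(f\cdot,\cdot)$ is alternating, so $f$ has rank at least 2 modulo $\ell$. All of $\mathcal O^-$ kills the image of $f$ modulo $\ell$.

Therefore $r_\ell=2$, and $\mathcal O^-$ kills the kernel of $c$ modulo $\ell$. By adjointness, $\mathcal O^-\Lambda_\ell\subset c\Lambda_\ell+\ell\Lambda_\ell=c\Lambda_\ell$. So $\mathcal O_{F,\ell}=c^{-1}\mathcal O_\ell^-$ preserves $\Lambda_\ell$, a contradiction. This proves the claim.

For $\mathfrak p$ above $\ell\in\Sigma_1$, the map $\mu$ thus reduces to a nonzero binary quadratic form over $\mathcal O_F/\mathfrak p$. Hence $\omega_\ell=\prod_{\mathfrak p\mid\ell}\omega_{\mathfrak p}$, where, after trivializing $\mathfrak n_\ell$,
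$$\omega_{\mathfrak p}(y)=1\pm\Big(\frac y{\mathfrak p}\Big)\ \text{ in rank one},\qquad\omega_{\mathfrak p}(y)=1\pm\Big(\mathbf 1_{\mathfrak p\mid y}-\frac1{N\mathfrak p}\Big)\ \text{ in rank two}.$$
The product of the norms of the primes of rank one is at most $R$.

All the other factors of the summand, extended by zero from $\mathfrak n$ to $\mathcal O_F\mathfrak n$, have period $M=H^{O(\kappa+\kappa_0)}$. Expand them in multiplicative characters, separately for each value of the greatest common divisor of $y$ and $M$.

Our sum becomes a linear combination of sums $\sum_{y\in\mathfrak b}\xi(y)\varphi(Uy)$, with coefficients of total size $\ll m_gM^{O(1)}H^\varepsilon$. Here $\mathfrak b\subset\mathcal O_F\mathfrak n$ is an $\mathcal O_F$-lattice, and $\xi$ is a Dirichlet character on $\mathfrak b/\mathfrak f\mathfrak b\cong\mathcal O_F/\mathfrak f$ with $N\mathfrak f\le M^2R$. For an absolute $\delta_0>0$, each such sum equals
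$$\frac{\operatorname{mean}(\xi)\int\varphi}{U^2\operatorname{covol}\mathfrak b}+O\Big(\frac{d_F\,N\mathfrak f^{1/4-\delta_0}}{(U^2\operatorname{covol}\mathfrak b)^{1/2}}\Big). \tag{5.6}$$

To see this, apply Mellin inversion on the idele class group of $F$. This writes the sum as an integral of Tate zeta integrals. Move the contour to $\operatorname{Re}s=\frac12$. The pole at $s=1$ gives the main term. The remainder is $(\sqrt{d_F}/(U^2\operatorname{covol}\mathfrak b))^{1/2}$ times an average of Hecke $L$-values of modulus $\mathfrak f$ on the critical line. The weights in this average have bounded total mass and decay rapidly in the archimedean parameters.

These Hecke $L$-functions are $L$-functions of $\mathrm{GL}_2$ over $\mathbb Q$, or products of two Dirichlet $L$-functions, with conductor dividing $d_FN\mathfrak f$. By Michel–Venkatesh [MV, Theorem 1.1], they are $\ll\mathcal C^{1/4-\delta_0}$ on the critical line, where $\mathcal C$ is the analytic conductor. Decreasing $\delta_0$ absorbs the missing Euler factors at $\mathfrak f$. This proves (5.6).

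The main terms add up to $X/N\mathfrak d$. Since $R\le D$, the total error is
$$\ll XH^{O(\kappa+\kappa_0)+\varepsilon}D^{-\delta_0}. \tag{5.7}$$
Recall that $D\gg H^{1/3}$. Choose $\kappa_0$ small in terms of $\delta_0$, and then $\kappa$ small in terms of $\kappa_0$. Both (5.5) and (5.7) are then $O(XH^{-3\kappa})$. ∎

### 5.4. The sieve

We use the method of Erdős and Shiu [Sh]. Sieve bounds of this kind were applied to torus orbits by Khayutin [Kh]. Put $z=H^{\kappa/6}$. In this subsection all ideals are prime to $\Sigma$.

**Lemma 11.** *For $g,U\le H^\kappa$ we have*
$$\sum_{y\in\mathfrak n}\varphi(Uy)w_g(y)r(\mathfrak a_y)\ll X\,\Pi,\qquad\text{where }\ \Pi=\prod_{N\mathfrak p\le z}\Big(1+\frac{\chi(\mathfrak p)}{N\mathfrak p}\Big).$$

*Proof.* Let $\mathfrak A\subset\mathcal O_K$ have relative norm $\mathfrak a_y$. Order its prime factors, with multiplicity, by the norms of the primes of $F$ below them. Write $\mathfrak A=\mathfrak B\mathfrak C$, where $\mathfrak B$ is the longest initial product with $N\mathfrak B\le z^3$. Let $\mathfrak b,\mathfrak c$ be the relative norms of $\mathfrak B,\mathfrak C$.

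Let $j\ge1$ be least such that all primes dividing $\mathfrak c$ have norm greater than $z^{1/j}$. Since $N\mathfrak a_y\le H^{O(1)}$, we have $r(\mathfrak c)\ll\min(2^{O(j)},H^\varepsilon)$. If $j\ge2$, then $N\mathfrak b>z$, and all primes dividing $\mathfrak b$ have norm at most $z^{1/(j-1)}$.

Fix $j$ and $\mathfrak B$. Apply Selberg's upper bound sieve [IK, Chapter 6] of level $z^2$, using Lemma 10 for moduli of norm at most $z^5$. The sieve has dimension at most 2, uniformly in $F$. It shows that the total weight of those $y$ for which $\mathfrak b\mid\mathfrak a_y$ and $\mathfrak a_y/\mathfrak b$ has no prime factor of norm at most $z^{1/j}$ is
$$\ll\frac{j^2X}{N\mathfrak b}\prod_{N\mathfrak p\le z}\Big(1-\frac1{N\mathfrak p}\Big).$$

Let $C_0$ be a large constant, and put $\alpha=\min(C_0(j-1)/\log z,\,1/3)$. Rankin's trick bounds the sum over the admissible $\mathfrak B$:
$$\sum_{\mathfrak B}\frac1{N\mathfrak b}\le z^{-\alpha}\sum_{\mathfrak B}N\mathfrak b^{\alpha-1}\ll_{C_0}z^{-\alpha}\prod_{N\mathfrak p\le z}\Big(1+\frac{1+\chi(\mathfrak p)}{N\mathfrak p}\Big).$$
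The whole sum is therefore
$$\ll X\,\Pi\sum_{j\ll\log z}j^2\min(2^{O(j)},H^\varepsilon)\max\big(\exp(-C_0(j-1)),\,z^{-1/3}\big).$$
For large $C_0$ and small $\varepsilon$ this is $O(X\Pi)$. ∎

*Proof of Proposition 8.* By Mertens' estimates, $\Pi\ll(\log\log H)^2L(1+1/\log H,\chi)$. Combining (5.4), Lemma 11, (5.3) and (3.1), we find
$$\mathcal N(U)\ll U^{-2}(\log\log H)^{O(1)}\,h/\log H\qquad(1\le U\le H^\kappa).$$
Insert this in (5.2), add (5.1), and use $h\gg\log H$. ∎

## 6. Proofs of the theorems

Let $\mathcal A_2$ be the moduli stack of principally polarized abelian surfaces over $\mathbb Z$. Products of elliptic curves form a smooth relative divisor $\mathcal Z\subset\mathcal A_2$. Its complement consists of the Jacobians of smooth curves.

Over $\mathbb C$ the divisor of $\chi_{10}$ is $2\mathcal Z$ [I]. The same holds over $\mathbb Z$, by the $q$-expansion principle and the irreducibility of the fibres of $\mathcal A_2$ [FC]. This gives the description of $\beta_p$ in §1. It also shows that $A_t$ is $p^{-n}$-close to a product whenever $|\chi_{10}(A_t)|_p\le p^{-2(n+2)}$.

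*Proof of Theorem 2.* Part 1 is contained in Proposition 4.

For part 3, Proposition 5 gives
$$\beta_p(C)\le2\log p\,\Big(3+\sum_{n\ge1}\min\big(1,O_{p,\varepsilon}(H^\varepsilon p^{-n/2})\big)\Big)\le4\varepsilon\log H+O_{p,\varepsilon}(1).$$
Since $\varepsilon$ is arbitrary, $\beta_p(C)=o(\log H)$.

For part 2, compute the degree of the Hodge bundle using the section $\chi_{10}$ of its tenth power. This gives
$$10h=\sum_p\beta_p(C)+\beta_\infty(C)+O(1),$$
where $\beta_\infty(C)$ is the mean of $-\log\big(|\chi_{10}(Z)|(\det\operatorname{Im}Z)^5\big)$ over the reduced period matrices of the conjugates of $A$. Since $\chi_{10}$ is a cusp form, $\beta_\infty(C)\ge-O(1)$.

For reduced $Z$ we have $\det\operatorname{Im}Z\gg1$ and, by [HP, §5],
$$|\chi_{10}(Z)|\gg\min(1,|z_{12}|)^2\exp(-2\pi\operatorname{tr}\operatorname{Im}Z).$$
The second standard basis vector is a period of squared length $((\operatorname{Im}Z)^{-1})_{22}\ll1/\operatorname{tr}\operatorname{Im}Z$. So $\operatorname{tr}\operatorname{Im}Z\ll Y$. Hence $\beta_\infty(C)$ is at most a constant times the mean of
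$$1+Y+\log^+(1/|z_{12}|).$$
The mean of $Y$ is $o(h)$ by Proposition 8. The mean of the last term is $o(\log H)$ by Proposition 5, exactly as for part 3. So $\beta_\infty(C)=o(h)$, which proves part 2. ∎

*Proof of Theorem 1.* If $C$ has potentially good reduction outside $S$, then $\sum_p\beta_p(C)=\sum_{p\in S}\beta_p(C)$. As $H\to\infty$, Theorem 2 shows that the left side is $\gg\log H$ and the right side is $o(\log H)$. So $H$ is bounded in terms of $S$.

There are finitely many quartic orders of bounded discriminant. Each has finitely many classes of lattices and finitely many CM types. An abelian surface has finitely many principal polarizations up to isomorphism. Torelli's theorem completes the proof. ∎
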